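\documentclass[pre,twocolumn,noshowpacs]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}
\begin{document}

\title{Temperature-driven loss of sound and heat conduction in one-dimensional momentum-conserving systems with soft-type interparticle interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations have suggested that soft anharmonicity, like hard anharmonicity, always leads to superdiffusive heat transport in a momentum-conserving chain. We prove that this fails for soft potentials that confine logarithmically, $V(\xi)\simeq\ln|\xi|$. Below the temperature $T=1/3$ such a chain carries sound, and its Green-Kubo conductivity is bounded away from zero. For $1/3<T<1$ momentum spreads over a distance $t^{1/z+o(1)}$ with the exact exponent $z=(1+T)/[2(1-T)]$, and heat spreads no faster. For $T>3/5$ heat is therefore subdiffusive and the conductivity is zero. The dynamics is Hamiltonian, with no pinning, disorder or noise, and no ergodic hypothesis is used. The mechanism is the slow relaxation of rare long bonds.
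\end{abstract}
\maketitle

\section{Introduction}
Whether Fourier's law holds in a one-dimensional (1D) lattice is thought to be decided largely by its conservation laws~\cite{LLP,Dhar}. When momentum is conserved and the potential is confining, the conductivity is expected to diverge, and the heat peak to broaden as $t^{1/\gamma}$ with $\gamma<2$. Fluctuating hydrodynamics predicts $\gamma=5/3$ in general and $\gamma=3/2$ for an even potential at zero pressure~\cite{Spohn}, although the even case is still debated~\cite{LLP26}. Finite conductivities have been reported for bounded potentials that let a bond break~\cite{GS,SK}. In simulations, restoring the confinement restores the divergence~\cite{KS}.

Xiong~\cite{Xiong} asked whether softness of the interaction changes this picture. For $V(\xi)=|\xi|-\ln(1+|\xi|)$ he found numerically that heating lowers the sound velocity and moves $\gamma$ from $1$ to about $5/3$. He concluded that soft-type (ST) and hard-type anharmonicity both lead to superdiffusion in general.

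Few rigorous results are available to test such a conclusion. Conserved quantities and their products give lower bounds on transport~\cite{Mazur,Prosen,Doyon}. Upper bounds are rarer. The closest to ours is due to De Roeck, Huveneers and Olla~\cite{DHO}, who proved subdiffusion in a pinned, disordered chain with sparse anharmonicity. Their bottlenecks are fixed in the Hamiltonian, and they note that in generic classical chains bottlenecks are expected to be too short-lived to cause subdiffusion. Subdiffusion has also been seen numerically in some pinned and long-range lattices~\cite{XLC}.

In this work we show that the conclusion of Ref.~\cite{Xiong} does not hold for all ST interactions. A chain with a logarithmically confining potential creates its own bottlenecks, and they live long enough to turn it from a conductor at low temperature into a thermal insulator at high temperature. We also determine the exponent of its momentum spread exactly, as a function of $T$. We know of no earlier proof of a vanishing conductivity, or of an exact nontrivial spreading exponent, in a momentum-conserving anharmonic chain without disorder or noise. The potential of Ref.~\cite{Xiong} is shown to stay on the conducting side at every temperature.

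Section II defines the model and Sec.~III the observables and the tools. The results on heat are given in Sec.~IV. Section V establishes the mechanism, completes the proofs, and treats the momentum spread and the phonon spectrum. Section VI summarizes what is proved and what remains open.

\section{Model}
We take $L$ particles of unit mass, with displacements $r_k$, stretches $\xi_k=r_{k+1}-r_k$ and Hamiltonian
\begin{equation}
H=\sum_{k=1}^{L}\left[p_k^2/2+V(\xi_k)\right].
\end{equation}
The variables $(\xi_k,p_k)$ are periodic in $k$ and obey
\begin{equation}
\dot\xi_k=p_{k+1}-p_k,\qquad \dot p_k=V'(\xi_k)-V'(\xi_{k-1}).
\end{equation}
The potential is even and $C^2$, with $V''$ bounded. Averages $\av{\cdot}$ refer to the invariant measure $\propto e^{-H/T}\prod_k\dd\xi_k\dd p_k$, which is the equilibrium state at zero pressure. All the $\xi_k$ and $p_k$ are independent in this state. We assume that it is normalizable and that $\av{V^2}<\infty$.

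A convenient family of ST interactions is
\begin{equation}\label{family}
V_b'(\xi)=\frac{\xi}{(1+|\xi|)^{b}},\qquad b>0 .
\end{equation}
Each has a single well and a restoring force weaker than the harmonic one. The case $b=1$ is the model of Ref.~\cite{Xiong}. For $b<2$ all moments of $\xi$ are finite, and for $b>2$ there is no equilibrium state. The borderline member is
\begin{equation}\label{V2}
V_2(\xi)=\ln(1+|\xi|)-\frac{|\xi|}{1+|\xi|}.
\end{equation}
More generally, we call $V$ \emph{logarithmic} if
\begin{equation}\label{log}
V(\xi)=\ln(1+|\xi|)+O(1),\quad |V'(\xi)|\le \frac{C}{1+|\xi|}.
\end{equation}
An analytic example is $\frac12\ln(1+\xi^2)$. For these potentials equilibrium requires $T<1$, and it exists only at zero pressure. The stretch has a power-law tail,
\begin{equation}\label{tail}
\Pr(|\xi|\ge R)\asymp R^{-s}\quad(R\ge1),\qquad s=\frac1T-1 .
\end{equation}
Hence $\av{\xi^2}<\infty$ exactly when $T<1/3$. For $1/3<T<1$, that is $0<s<2$, we define
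\begin{equation}\label{z}
z=\frac{2+s}{2s}=\frac{1+T}{2(1-T)}>1 .
\end{equation}

\section{Method}
Let $\cL$ be the time derivative along the flow, and write $\|f\|^2=\av{|f|^2}$. The momentum and heat densities and their currents are
\begin{align}
g^p_k&=p_k, & j^p_k&=-V'(\xi_k),\nonumber\\
g^Q_k&=\tfrac12p_k^2+V(\xi_{k-1})-e, & j^Q_k&=-p_kV'(\xi_k),
\end{align}
where $e$ is the mean energy per particle. In both cases
\begin{equation}\label{cont}
\cL g_k=j_{k-1}-j_k ,
\end{equation}
and the $g_k$ are independent and centered, with a variance $\chi$. We drop the label $p$ or $Q$ when a formula holds for both.

The spread is described by $\rho(m,t)=\av{g_m(t)g_0(0)}/\chi$ and its Fourier transform $\hat\rho(q,t)$. Distances are counted in particle labels, as in Ref.~\cite{Spohn}, whereas Ref.~\cite{Xiong} uses spatial bins. With $J=\sum_kj_k$, we define
\begin{equation}
\sigma^2(t)=\frac{1}{\chi L}\Big\|\int_0^tJ(t')\,\dd t'\Big\|^2 .
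\end{equation}
In the infinite chain this is the second moment $\sum_mm^2\rho(m,t)$.

For a centered observable $O$ with spectral measure $\mu_O$, put
\begin{equation}
[O]_t=\int_0^\infty\! e^{-t'/t}\av{O(t')O(0)}\frac{\dd t'}{t}
=\int\frac{\mu_O(\dd\omega)}{1+\omega^2t^2}.
\end{equation}
The time-averaged second moment and the Green-Kubo conductivity with cutoff time $t$ are
\begin{align}
\bar\sigma^2(t)&=\int_0^\infty e^{-t'/t}\sigma^2(t')\frac{\dd t'}{2t}=\frac{t^2[J]_t}{\chi L},\\
\kappa(t)&=\frac{t\,[J^Q]_t}{T^2L}=\frac{\chi_Q}{T^2}\,\frac{\bar\sigma_Q^2(t)}{t}.
\end{align}
The conductivity is obtained by letting $L\to\infty$ and then $t\to\infty$.

The following standard inequalities reduce every dynamical estimate to a static one. Part (i) is used in Refs.~\cite{BH,DHO}, and part (ii) is the resolvent form of Mazur's bound~\cite{Mazur}.

\begin{lemma}\label{tools}
Let $O$ be centered, and let $u,W,\cL u,\cL W$ be square integrable.

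(i) If $O=\cL u+w$, then
\[
\Big\|\int_0^tO\,\dd t'\Big\|\le2\|u\|+t\|w\|,\qquad [O]_t^{1/2}\le\frac{\|u\|}{t}+\|w\| .
\]

(ii) $[O]_t\ge\av{OW}^2/\left(\Var W+t^2\|\cL W\|^2\right)$.

(iii) If the $f_k$ are the translates of a function of at most $\ell$ consecutive sites, then
\[
\Var\sum_k\beta_kf_k\le2\ell\,\|f_0\|^2\sum_k|\beta_k|^2 .
\]
\end{lemma}
\pf Part (i) follows from stationarity and from $\omega^2/(1+\omega^2t^2)\le t^{-2}$. Part (ii) is the Cauchy-Schwarz inequality with spectral weights $(1+\omega^2t^2)^{\mp1/2}$. For (iii), each $f_k$ is correlated with fewer than $2\ell$ translates.\epf

Our test functions are locally Lipschitz, which suffices for the chain rule along almost every trajectory. We often integrate by parts, using $\av{V'(\xi)f(\xi)}=T\av{f'(\xi)}$. The symbols $\lesssim$ and $\asymp$ hide constants that depend only on $V$ and $T$. Bounds containing $z$ hold for all large $t$, uniformly in $L\ge t$.

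\section{Heat spread and its scaling}
The main result on heat is the following.

\begin{theorem}\label{heat}
Let $V$ be logarithmic and $1/3<T<1$. Then
\begin{gather}
\sigma_Q^2(t)\lesssim t^{2/z}\ln^8t,\label{h1}\\
1-\operatorname{Re}\hat\rho_Q(q,t)\lesssim q^2\,t^{2/z}\ln^8t\quad\text{for all }q,\label{h2}\\
t^{1/z}\ln^{-8}t\lesssim\bar\sigma_Q^2(t)\lesssim t^{2/z}\ln^8t.\label{h3}
\end{gather}
\end{theorem}
The proof is given in Sec.~V. In terms of the conductivity, Eq.~\eqref{h3} reads
\begin{equation}\label{kappa}
t^{\frac{1-3T}{1+T}}\ln^{-8}t\lesssim\kappa(t)\lesssim t^{\frac{3-5T}{1+T}}\ln^8t .
\end{equation}
Thus \emph{the conductivity vanishes for $3/5<T<1$}. Heat is not frozen there: its second moment lies between two powers of $t$, both positive and smaller than one.

Equation~\eqref{h2} controls the scaling of the peak. If $\rho_Q$ has a nontrivial scaling form of width $t^{1/\gamma}$, then $\operatorname{Re}\hat\rho_Q(qt^{-1/\gamma},t)$ stays away from $1$ for some fixed $q$. This forces
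\begin{equation}
\gamma\ge\frac{1+T}{2(1-T)} .
\end{equation}
The values $3/2$, $5/3$ and $2$ are therefore excluded above $T=1/2$, $7/13$ and $3/5$, respectively. At $T=0.75$, Ref.~\cite{Xiong} finds $\gamma\simeq1.66$ for $b=1$. For $b=2$ at the same temperature, $\gamma\ge7/2$ and $\kappa(t)\lesssim t^{-3/7}\ln^8t$.

To see that there is a true transition, we need a lower bound at low temperature. When $\av{\xi^2}<\infty$, define
\begin{equation}\label{c}
c^2=T/\av{\xi^2},\qquad \delta^2=\av{V''}-c^2 .
\end{equation}
Here $c$ is the hydrodynamic sound velocity of an even potential at zero pressure~\cite{Spohn}. The next theorem is an explicit form of the quadratic-charge bound of Prosen and Doyon~\cite{Prosen,Doyon}.

\begin{theorem}\label{cond}
If $V$ is not harmonic and $\av{\xi^2}<\infty$, then
\[
\liminf_{t\to\infty}\,\liminf_{L\to\infty}\kappa(t)\ge\frac{c^2}{2\delta}>0 .
\]
\end{theorem}
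\pf Let $f(\xi)=V'(\xi)-c^2\xi$. Integration by parts gives $\av{f\xi}=0$ and $\av{f^2}=T\delta^2$, so $\delta>0$. Take
\[
W=\sum_{k,l}\alpha_{k-l}\,p_k\xi_l,\qquad \alpha_m=\alpha_{1-m}.
\]
The sequence $d_m=\alpha_m-\alpha_{m+1}$ is odd. The terms $p_kp_l$ and $c^2\xi_k\xi_l$ therefore cancel in $\cL W$, leaving $\cL W=\sum_{k\ne l}d_{k-l}f(\xi_k)\xi_l$. By independence,
\begin{gather*}
\av{J^QW}=-LT^2\alpha_0,\qquad \|W\|^2=LT\av{\xi^2}\sum_m\alpha_m^2,\\
\|\cL W\|^2=LT\delta^2\av{\xi^2}\sum_md_m^2 .
\end{gather*}
Lemma~\ref{tools}(ii) gives
\[
\kappa(t)\ge\frac{c^2t\,\alpha_0^2}{\sum_m\alpha_m^2+\delta^2t^2\sum_md_m^2}.
\]
Choose $\alpha_m=e^{-|m-1/2|/(\delta t)}$ for $|m-1/2|<L/4$, and zero otherwise. As $L\to\infty$ and then $t\to\infty$, we have $\alpha_0\to1$, $\sum\alpha_m^2\sim\delta t$ and $\sum d_m^2\sim1/(\delta t)$.\epf

Theorem~\ref{cond} covers every $V_b$ with $b<2$ at all temperatures, including the model of Ref.~\cite{Xiong}. It also covers logarithmic potentials for $T<1/3$. Within the family~\eqref{family}, then, $b=2$ is exactly the softness at which an insulating phase appears, and the chain~\eqref{V2} passes from conductor to insulator on heating.

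\section{Underlying mechanism}
We first give the scaling picture, which serves only as a guide to the proof. A bond of length $R$ transmits a force of order $1/R$. By Eq.~\eqref{tail}, such bonds are about $R^s$ sites apart. The cluster between two of them moves with a thermal velocity $R^{-s/2}$, so the gap survives for a time $R^{1+s/2}$. The bonds that last until time $t$ thus have length
\begin{equation}\label{R}
R=t^{2/(2+s)},\qquad\text{so that}\quad R^s=\frac{t^2}{R^2}=t^{1/z}.
\end{equation}
Heat and momentum remain trapped between them.

The same $z$ governs the density of states of a harmonic chain with frozen random springs of stiffness $\xi_k^{-2}$~\cite{ABSO,AOI}. Here nothing is frozen, and the lifetime has to be proved. The difficulty is that $\xi_k$ changes at a rate of order one however large it is, so the indicator of a long bond is not a slow variable.

\subsection{Long bonds}
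In this subsection $V$ is logarithmic, $0<s<2$, $R$ is large, and $\Lambda=\ln R$.

\begin{lemma}\label{trunc}
There is a constant $C_0$ such that, if $X$ is a linear combination of at most $m$ stretches with coefficients in $[-1,1]$, then for all $A>0$
\[
\av{\min(X^2,A^2)}\le C_0\,mA^{2-s}.
\]
\end{lemma}
\pf Let $X'$ be the same sum with each $\xi_k$ replaced by $\xi_k\mathbf 1_{|\xi_k|\le A}$. Then $\min(X^2,A^2)\le X'^2+A^2\sum_k\mathbf 1_{|\xi_k|>A}$. The terms of $X'$ are independent and symmetric, so the average is at most $m\av{\min(\xi^2,A^2)}$. Equation~\eqref{tail} and $s<2$ give the claim.\epf

We now build a slow indicator by measuring the gap between centers of mass. Set $A=R/\sqrt{6\Lambda}$ and $\epsilon=\min\{1,1/(32C_0)\}$. Let $M=2^n$ be the largest power of two not exceeding $\epsilon A^s$. Then $M\asymp R^s\Lambda^{-s/2}$ and $n\le3\Lambda$.

For $0\le i\le n$, the centers of mass of $2^i$ particles on the two sides of bond $0$ are
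\[
a_i^+=2^{-i}\sum_{k=1}^{2^i}r_k,\qquad a_i^-=2^{-i}\sum_{k=1}^{2^i}r_{1-k}.
\]
For $0\le i<n$ put $X_i^\pm=\pm(a_{i+1}^\pm-a_i^\pm)$. These variables have two useful properties.

First, $X_i^\pm$ is a combination of fewer than $2^{i+1}$ stretches with coefficients in $[0,1/2]$, and it does not involve $\xi_0$.

Second, $\cL X_i^\pm$ is a combination of $2^{i+1}$ momenta, with coefficient $2^{-i-1}$ on one half of the block and $-2^{-i-1}$ on the other. These coefficient vectors are Haar wavelets and are mutually orthogonal. Hence the $\cL X_i^\pm$ are independent Gaussians of variance $T2^{-i-1}$, and they are independent of the stretches.

Define
\[
D=a_n^+-a_n^-,\qquad N^2=\sum_{i,\pm}(X_i^\pm)^2 .
\]
Since $D=\xi_0+\sum_{i,\pm}X_i^\pm$, we have
\begin{equation}\label{DN}
|D-\xi_0|\le\sqrt{2n}\,N\le RN/A .
\end{equation}
With the ramp $\theta(x)=\min\{1,\max\{0,x\}\}$, the indicator is
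\begin{equation}
\psi_0=\theta\!\left(\frac{|D|}{R}-2\right)\theta\!\left(2-\frac{2N}{A}\right).
\end{equation}
Its translates are denoted by $\psi_k$. Each depends only on the stretches at distance less than $M$ from bond $k$.

\begin{lemma}\label{cut}
(a) Both $\psi_k$ and $\cL\psi_k$ vanish unless $|\xi_k|\ge R$.

(b) $\|\cL\psi_k\|^2\lesssim\Lambda^3R^{-2-2s}$.

(c) Let $\ell=\lceil KR^s\Lambda\rceil$, with $K$ a large enough constant. The probability that none of $\psi_1,\dots,\psi_{\ell-1}$ equals $1$ is at most $R^{-2}$.
\end{lemma}
\pf (a) Both functions vanish unless $|D|\ge2R$ and $N\le A$. Equation~\eqref{DN} then gives $|\xi_0|\ge R$.

(b) By (a) and the chain rule,
\[
|\cL\psi_0|\le\mathbf 1_{|\xi_0|\ge R}\left(\frac{|\cL D|}{R}+\frac{2|\cL N|}{A}\mathbf 1_{A/2\le N\le A}\right).
\]
The bracket is independent of $\xi_0$, and $\|\cL D\|^2=2T/M$. Given the stretches, $\cL N=N^{-1}\sum X_i^\pm\cL X_i^\pm$ has variance $TN^{-2}\sum2^{-i-1}(X_i^\pm)^2$. On the event $N\le A$ every $|X_i^\pm|$ is at most $A$. Lemma~\ref{trunc} therefore gives
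\begin{align*}
\av{(\cL N)^2\mathbf 1_{A/2\le N\le A}}
&\le\frac{4T}{A^2}\sum_{i,\pm}\frac{\av{\min((X_i^\pm)^2,A^2)}}{2^{i+1}}\\
&\le8TC_0\,nA^{-s}.
\end{align*}
It follows that
\[
\|\cL\psi_0\|^2\lesssim R^{-s}\left(\frac1{MR^2}+\frac{n}{A^{2+s}}\right)\lesssim\frac{\Lambda^{2+s/2}}{R^{2+2s}},
\]
and $2+s/2<3$.

(c) By Eq.~\eqref{DN}, $\psi_0=1$ on the event
\[
E_0=\{|\xi_0|\ge4R,\ N\le A/2\}.
\]
Markov's inequality and Lemma~\ref{trunc} give
\[
\Pr(N>A/2)\le\frac{4}{A^2}\sum_{i,\pm}\av{\min((X_i^\pm)^2,A^2)}\le\frac{16C_0M}{A^s}\le\frac12 .
\]
Let $\eta=\Pr(|\xi|\ge4R)\asymp R^{-s}$. The translated events satisfy $\Pr(E_k)\ge\eta/2$ and, for $k\ne l$, $\Pr(E_k\cap E_l)\le\eta^2$. For large $R$ we have $M\eta\le1/2$. By inclusion-exclusion, at least one $E_k$ occurs in a group of $M$ consecutive bonds with probability at least
\[
M\eta/2-M^2\eta^2/2\ge M\eta/4 .
\]
Groups starting $3M$ sites apart are independent, and at least $\ell/(4M)$ of them fit in the interval. The probability in question is at most $e^{-\ell\eta/16}$, which is below $R^{-2}$ for large $K$.\epf

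Since $\av{\psi_k}\asymp R^{-s}$, part (b) expresses the lifetime $R^{1+s/2}$, up to logarithms. It is analogous to the capacity estimates for the condensate of a zero-range process~\cite{AGL}.

Next we move the current from bond $0$ to the first long bond on its right. Moving a current to a bottleneck is the strategy of Ref.~\cite{DHO}. The new feature is that our bottleneck is a dynamical object, whose time derivative must be controlled.

\begin{lemma}\label{key}
For both heat and momentum one can write $j_0=\cL u+w$, where $u$ and $w$ depend on at most $3\ell$ consecutive sites and
\begin{equation}
\|u\|^2\lesssim\ell,\qquad\|w\|^2\lesssim\Lambda^7R^{-2}.
\end{equation}
\end{lemma}
\pf Put
\begin{equation}\label{u}
\Phi_k=\prod_{y=1}^{k-1}(1-\psi_y),\qquad u=\sum_{k=1}^{\ell}\Phi_kg_k .
\end{equation}
Let $S=\max_{k\le\ell}|g_1+\dots+g_k|$. The weights $\Phi_k$ are nonincreasing and lie in $[0,1]$, so summation by parts gives $|u|\le S$. Doob's inequality gives $\|S\|^2\le4\chi\ell$.

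Equation~\eqref{cont} and the identity $\Phi_y-\Phi_{y+1}=\Phi_y\psi_y$ show that $w=j_0-\cL u$ is the sum of
\[
w_1=\sum_{y=1}^{\ell-1}\Phi_y\psi_yj_y,\quad w_2=\Phi_\ell j_\ell,\quad w_3=-\sum_{k=1}^{\ell}g_k\cL\Phi_k .
\]

In $w_1$ the weights $\Phi_y\psi_y$ sum to at most $1$ and do not involve the momenta. Where they are nonzero, $|V'(\xi_y)|\le C/R$. Jensen's inequality gives $\|w_1\|^2\lesssim R^{-2}$.

Since $V'$ is bounded, Lemma~\ref{cut}(c) gives $\|w_2\|^2\lesssim R^{-2}$.

For the last term, write
\[
w_3=\sum_{y=1}^{\ell-1}\cL\psi_y\sum_{k=y+1}^{\ell}g_k\prod_{y'<k,\ y'\ne y}(1-\psi_{y'}).
\]
The inner weights are again nonincreasing and in $[0,1]$, so each inner sum is at most $2S$ in modulus. Let $\nu$ count the bonds $1\le y<\ell$ with $|\xi_y|\ge R$. By Lemma~\ref{cut}(a),
\begin{equation}\label{w3}
w_3^2\le4S^2\Big(\sum_y|\cL\psi_y|\Big)^2\le4S^2\nu\sum_y(\cL\psi_y)^2 .
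\end{equation}
Consider the event $\mathcal G=\{S^2\le K'\ell\Lambda,\ \nu\le K'\Lambda\}$. Lemma~\ref{cut}(b) and $\ell\asymp R^s\Lambda$ give
\[
\av{w_3^2\mathbf 1_{\mathcal G}}\lesssim\ell\Lambda\cdot\Lambda\cdot\ell\Lambda^3R^{-2-2s}\lesssim\Lambda^7R^{-2}.
\]

It remains to treat the complement of $\mathcal G$. The variable $g_k$ has a finite exponential moment, because $\av{e^{\lambda V}}<\infty$ for $\lambda<s$. The variable $\nu$ is binomial with mean $O(\Lambda)$. The maximal Bernstein inequality and the Chernoff bound then give $\Pr(\mathcal G^c)\le R^{-40}$ for a large enough constant $K'$.

Also, $|\cL\psi_y|$ is bounded by a sum of $2n+1$ moduli of Gaussians of bounded variance. The first inequality in Eq.~\eqref{w3} and H\"older's inequality yield $\av{w_3^4}^{1/2}\lesssim\ell^4n^2\lesssim R^{9}$. By Cauchy-Schwarz, $\av{w_3^2\mathbf 1_{\mathcal G^c}}\lesssim R^{-11}$.

Finally, $u$ and $w$ involve only sites between $1-M$ and $\ell+M$, and $M\ll\ell$.\epf

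\noindent\emph{Proof of the upper bounds in Theorem~\ref{heat}.} Choose $R$ as in Eq.~\eqref{R}. Then $\ell\ll t\le L$, since $z>1$. The translates of Lemma~\ref{key} give $j_k=\cL u_k+w_k$. Here $\av{w_k}=0$, and the mean of $u_k$ may be subtracted. For any weights $\beta_k$, Lemma~\ref{tools}(i) and (iii) give
\begin{align}
\Big\|\int_0^t\sum_k\beta_kj_k\,\dd t'\Big\|^2
&\lesssim\ell\left(\ell+\frac{t^2\Lambda^7}{R^2}\right)\sum_k|\beta_k|^2\nonumber\\
&\lesssim t^{2/z}\ln^8t\,\sum_k|\beta_k|^2 .\label{master}
\end{align}
The same bound holds for $t^2[\sum_k\beta_kj_k]_t$. Taking $\beta_k=1$ proves Eq.~\eqref{h1} and the upper bound in Eq.~\eqref{h3}.

For the mode $\hat g=L^{-1/2}\sum_ke^{iqk}g_k$ we have
\begin{gather*}
\cL\hat g=(e^{iq}-1)L^{-1/2}\sum_ke^{iqk}j_k,\\
\|\hat g(t)-\hat g(0)\|^2=2\chi\,[1-\operatorname{Re}\hat\rho(q,t)] .
\end{gather*}
Equation~\eqref{master} with $\beta_k=e^{iqk}$ proves Eq.~\eqref{h2}. All of this applies equally to momentum.\epf

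\subsection{Momentum spread}
For momentum the upper bound is matched from below.

\begin{theorem}\label{mom}
(a) If $\av{\xi^2}<\infty$, then
\[
c^2t^2\le\sigma_p^2(t)\le\av{V''}t^2 .
\]
If in addition $V'(\xi)/\xi$ is positive and strictly decreasing for $\xi>0$, then $c$ decreases strictly with $T$.

(b) If $V$ is logarithmic and $1/3<T<1$, then
\[
t^{2/z}\lesssim\bar\sigma_p^2(t)\lesssim t^{2/z}\ln^8t .
\]
\end{theorem}
\pf (a) The upper bound follows from $\|J^p\|^2=LT\av{V''}$. For the lower bound, project $\int_0^tJ^p\dd t'$ on the conserved length $\sum_k\xi_k$ and use $\av{J^p\sum_k\xi_k}=-LT$.

For the monotonicity, integration by parts gives $\Cov(\xi^2,\xi V')=2T\av{\xi^2}$. The even function $2V-\xi V'$ has derivative $-\xi^2(V'/\xi)'$, so it increases strictly with $|\xi|$. It is thus positively correlated with $\xi^2$, which means $\Cov(\xi^2,V)>T\av{\xi^2}$. Hence
\[
\frac{\dd\av{\xi^2}}{\dd T}=\frac{\Cov(\xi^2,V)}{T^2}>\frac{\av{\xi^2}}{T},
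\]
and $T/\av{\xi^2}$ decreases.

(b) The upper bound was proved above. For the lower bound, keep $R$ as in Eq.~\eqref{R} and put $M_1=\lfloor\epsilon R^s\rfloor$. Let
\[
B=\sum_{|k|<M_1}\left(1-\frac{|k|}{M_1}\right)\xi_k .
\]
This is the distance between the centers of mass of $M_1$ particles on the two sides of bond $0$, so $\|\cL B\|^2=2T/M_1$. Let $G$ be $B/R$ clipped to $[-1,1]$. Then
\begin{equation}\label{G1}
|G|\le1,\qquad\av{G}=0,\qquad|\cL G|\le|\cL B|/R .
\end{equation}
Lemma~\ref{trunc} gives $\Pr(|B|\ge R)\le2C_0M_1R^{-s}\le1/2$. The coefficients of $B$ sum to $M_1$, so integration by parts yields
\begin{equation}\label{G2}
\sum_k\av{V'(\xi_k)G}=\frac{TM_1}{R}\Pr(|B|<R)\ge\frac{TM_1}{2R}.
\end{equation}
Let $W$ be the sum of all translates of $G$. By Lemma~\ref{tools}(iii), $\Var W\lesssim LM_1$ and $\|\cL W\|^2\lesssim L/R^2$. Lemma~\ref{tools}(ii) now gives
\[
\frac{[J^p]_t}{L}\gtrsim\frac{M_1^2/R^2}{M_1+t^2/R^2}\asymp R^{s-2}.
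\]
Multiplying by $t^2=R^{2+s}$ gives $\bar\sigma_p^2\gtrsim R^{2s}=t^{2/z}$.\epf

Part (a) proves, for every $V_b$, the decrease of the sound velocity that Ref.~\cite{Xiong} observed for $b=1$ and proposed as a generic feature. For a logarithmic potential, $c\asymp(1/3-T)^{1/2}$ as $T$ rises to $1/3$. Above that temperature the momentum exponent leaves its ballistic value $1$ continuously. It crosses the diffusive value $2$ at $T=3/5$ and diverges as $T\to1$.

The momentum of a cluster also carries some heat, and this gives the remaining bound.

\medskip\noindent\emph{Proof of the lower bound in Eq.~\eqref{h3}.} Use the functions $u_k,w_k$ of Lemma~\ref{key} for \emph{momentum}, with $u$ exactly as in Eq.~\eqref{u}, and define
\begin{equation}
\Pi=\sum_{k=1-2\ell}^{2\ell}p_k+u_{2\ell}-u_{-2\ell}.
\end{equation}
Equation~\eqref{cont} gives $\cL\Pi=w_{-2\ell}-w_{2\ell}$. Moreover $\Pi=\sum_k\phi_kp_k$, where the weights $\phi_k\in[0,1]$ depend only on the stretches and at most $5\ell$ of them are nonzero. Therefore
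\begin{equation}\label{Pi}
\|\Pi\|^2\le5T\ell,\qquad\|\cL\Pi\|^2\lesssim\Lambda^7R^{-2}.
\end{equation}
Since $M+M_1\ll\ell$, we have $\phi_k=1$ for $|k|<M_1$, and no $\phi_k$ depends on the stretches that enter $G$.

Averaging over the momenta gives
\[
\av{J^Q\,\Pi G}=-T\sum_k\av{V'(\xi_k)\phi_kG}.
\]
The terms with $|k|\ge M_1$ vanish, because $G$ is centered and independent of the other factors. By Eq.~\eqref{G2}, the remaining terms give $|\av{J^Q\,\Pi G}|\ge T^2M_1/(2R)$.

Given the stretches, $\Pi$ and $\cL B$ are jointly Gaussian, so $\|\Pi\,\cL G\|^2\lesssim\ell/(M_1R^2)\lesssim\Lambda R^{-2}$. With Eqs.~\eqref{G1} and \eqref{Pi}, this gives
\[
\|\Pi G\|^2\lesssim\ell,\qquad\|\cL(\Pi G)\|^2\lesssim\Lambda^7R^{-2}.
\]
Let $W$ be the sum of all translates of $\Pi G$, each of which involves $O(\ell)$ sites. Lemma~\ref{tools}(ii) and (iii) give
\[
\frac{[J^Q]_t}{L}\gtrsim\frac{M_1^2/R^2}{\ell^2+\ell\,t^2\Lambda^7/R^2}\gtrsim\frac{1}{R^2\Lambda^8}.
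\]
Multiplying by $t^2$ completes the proof of Theorem~\ref{heat}.\epf

\subsection{Phonon spectrum}
Let $P(\dd\omega)$ be the normalized power spectrum of the velocity of one particle. The quantity
\begin{equation}
h(t)=\int\frac{P(\dd\omega)}{1+\omega^2t^2}=\int_0^\infty e^{-t'/t}\rho_p(0,t')\frac{\dd t'}{t}
\end{equation}
measures the spectral weight at frequencies below $1/t$. It is also the time-averaged height of the momentum profile at the origin.

\begin{theorem}\label{spec}
If $V$ is logarithmic and $1/3<T<1$, then
\[
t^{-1/z}\ln^{-7}t\lesssim h(t)\lesssim t^{-1/z}\ln t .
\]
\end{theorem}
\pf We have $h=[p_1]_t/T$ and $\av{p_1\Pi}=T$. The lower bound follows from Lemma~\ref{tools}(ii) with $W=\Pi$, together with Eqs.~\eqref{Pi} and \eqref{R}.

For the upper bound, start from $p_1=\cL a_n^+-\sum_i\cL X_i^+$. Let $\tilde X_i$ be $X_i^+$ clipped to $[-R,R]$. Then $p_1=\cL\tilde u+\tilde w$, with
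\[
\tilde u=-\sum_i\tilde X_i,\qquad\tilde w=\cL a_n^+-\sum_i\mathbf 1_{|X_i^+|>R}\,\cL X_i^+ .
\]
Lemma~\ref{trunc} gives $\|\tilde u\|\le\sum_i(C_02^{i+1}R^{2-s})^{1/2}\lesssim R$. The same lemma and the independence of the $\cL X_i^+$ give
\[
\|\tilde w\|^2\le\frac{2T}{M}+2T\sum_i\frac{\Pr(|X_i^+|>R)}{2^{i+1}}\lesssim\Lambda R^{-s}.
\]
By Lemma~\ref{tools}(i), $h\lesssim R^2/t^2+\Lambda R^{-s}\lesssim t^{-1/z}\ln t$.\epf

The height and the width of the momentum profile thus scale with the same exponent. In this averaged sense the spectral density diverges at low frequency as $\omega^{1/z-1}$. The phonon softening seen in Ref.~\cite{Xiong} becomes a singularity at $\omega=0$.

\section{Summary}
We have proved that an ST interaction need not lead to superdiffusive heat transport. For every logarithmic potential, including the single well~\eqref{V2}, the results are as follows.
\begin{center}
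\begin{tabular}{ccc}
\hline
Temperature & Momentum spread & Heat\\
\hline
$T<1/3$ & ballistic & $\liminf\kappa>0$\\
$1/3<T<3/5$ & superdiffusive & sub-ballistic\\
$3/5<T<1$ & subdiffusive & $\kappa=0$\\
\hline
\end{tabular}
\end{center}
In the last two rows the momentum exponent is exactly $z=(1+T)/[2(1-T)]$. Momentum conservation and confinement together are therefore compatible with a vanishing conductivity. Sound is lost precisely when the stretch fluctuations $\av{\xi^2}$ become infinite.

Several questions are not settled here. The growth exponent of $\bar\sigma_Q^2$ is only bracketed between $1/z$ and $2/z$, and we have not located the conductor-insulator transition inside $1/3\le T\le3/5$. When $\av{\xi^2}<\infty$, and in particular for the potential of Ref.~\cite{Xiong}, we prove that the conductivity is positive but not that it diverges, and we do not determine $\gamma$. All results concern equilibrium correlations, and the steady state between heat baths remains to be studied.

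\end{document}
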